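# Membership and order in matrix groups over all finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas polynomial-time algorithm, with oracles for factoring and discrete logarithms, that computes the order of any matrix group over any finite field and solves its constructive membership problem. There is no restriction on the characteristic or on the composition factors. Consequently matrix group membership lies in NP ∩ coNP and can be decided in zero-error quantum polynomial time. The main tool is an algorithm for polynomial systems twisted by a square root of Frobenius. It also gives constructive recognition of all exceptional groups of Lie type in defining characteristic, and an algorithm for the Lang–Steinberg theorem for each Lie type in every characteristic.

## 1. Introduction

Let $G=\langle X\rangle\le \mathrm{GL}_d(\mathbb F)$, where $\mathbb F$ is a finite field of characteristic $p$. The two basic computational problems are to find $|G|$ and to solve *constructive membership*: decide whether a matrix lies in $G$ and, if so, write it as a straight-line program (SLP) in $X$.

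For $d=1$ these are order finding and the discrete logarithm problem. The accepted goal is therefore polynomial time relative to *the oracles*. These factor integers $p^i-1$ and compute logarithms to a primitive base in $\mathbb F_{p^i}$, for polynomially bounded $i$.

Cohen and Murray [CM] made Lang's theorem algorithmic in order to transfer computations from algebraic groups to finite groups of Lie type. They treat split groups, and for the exceptional types they need $p>3$. Twisted exceptional groups in characteristics 2 and 3 have also remained the obstacle to the two basic problems.

### Previous results

* Babai, Beals and Seress [BBS], building on [Lu, BeB, BB], solved both problems with the oracles in Monte Carlo polynomial time when **$p$ is odd**.
* Holt, Leedham-Green and O'Brien [HLO] gave a Las Vegas algorithm with oracles for the composition factors, **provided that none is** ${}^2B_2(q)$, ${}^2G_2(q)$, ${}^2F_4(q)$ or ${}^3D_4(2^f)$.
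* Liebeck and O'Brien [LO] constructively recognise exceptional groups in polynomial time, excluding the same four families. For Suzuki and Ree groups there are algorithms for the natural representations, and further results that are conditional or not polynomial in $\log q$ [Bä, BrB].
* Babai and Szemerédi [BS] showed in 1984 that membership is in NP, and that it is in coNP if all finite simple groups have short presentations. Such presentations are published for all families except ${}^2G_2(q)$. An unpublished 60-page proof for that family, by Hulpke, Kassabov, Seress and Wilson, is reported in [LNT]; we do not use it. Without it, non-membership for arbitrary matrix groups was known to lie in AM [Ba92] and in QCMA [LNT].

### New results

**Theorem A.** *There is a Las Vegas polynomial-time algorithm, using the oracles, that takes any finite field $\mathbb F$ and any $X\subseteq\mathrm{GL}_d(\mathbb F)$ and computes the order, the solvable radical and the composition factors of $G=\langle X\rangle$. Given $g\in \mathrm{GL}_d(\mathbb F)$, it decides whether $g\in G$ and, if so, writes $g$ as an SLP in $X$.*

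**Corollary B.** *Membership and order verification for matrix groups over finite fields are in* NP ∩ coNP. *Order and constructive membership can be computed in zero-error quantum polynomial time, without oracles.*

For $p=2$, even a Monte Carlo or bounded-error quantum algorithm was not known, to my knowledge. The missing ingredient is the next theorem, which is new for the four families above.

**Theorem C.** *Let $H=\langle Y\rangle$ be a quasisimple matrix group over a finite field of characteristic $p$. Suppose $H/Z(H)$ is isomorphic to a given exceptional simple group $S$ of Lie type in characteristic $p$, twisted or not. In Las Vegas polynomial time, without oracles, one can construct and evaluate an epimorphism $\pi$ from $H$ to the standard copy of $S$. With the oracles, one can find a preimage of any $s\in S$ as an SLP in $Y$.*

Theorem C rests on a result about equations. Let $k=\mathbb F_q$ carry an automorphism $\sigma$ of one of two kinds:

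* *ordinary:* $\sigma=1$;
* *twisted:* $p\in\{2,3\}$, $q=p^{2m+1}$ and $\sigma(t)=t^{p^{m+1}}$, so that $\sigma^2(t)=t^p$.

**Theorem D.** *Fix $n$ and $D$. Given polynomials $f_j\in k[x_1,\dots,x_n,y_1,\dots,y_n]$ of degree at most $D$, one can decide whether the system $f_j(a,\sigma a)=0$ has a solution $a\in k^n$, and find one if it does. The algorithm is Las Vegas, uses no oracles, and runs in time polynomial in $\log q$ and the number of equations.*

The ordinary case is known; see Huang and Wong [HW], whose strategy we extend. In the twisted case the equations have degree of order $\sqrt q$ in $a$, so the ordinary case does not apply. Corollary 3.3 deduces the Lang–Steinberg algorithm.

### Method

An exceptional group is a product of boundedly many random conjugates of one cyclic torus. Theorem D factors an element along such a product, and discrete logarithms turn the factors into an SLP. No involution or unipotent element has to be found. Combining equation solving with logarithms in a torus goes back to work on $\mathrm{SL}_2$ and the Suzuki groups [CLO, Bä].

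To obtain zero error without a short presentation of ${}^2G_2(q)$, we construct relators that suffice for the given matrix group, and certify this by computing first cohomology. That cohomology controls presentations of finite quotients is familiar from [GKKL2]. The final assembly follows the pattern of [BeB, BBS].

The proof uses the classification of finite simple groups. The constants are very large, and no claim of practicality is made.

## 2. Conventions and quoted results

A Las Vegas algorithm never gives a wrong answer, and reports failure with probability at most $1/2$. A Monte Carlo algorithm may err. Both probabilities can be made exponentially small. By restriction of scalars we assume $G\le\mathrm{GL}_d(p)$. We write $\operatorname{Rad}G$ for the solvable radical. Words and relators are stored as SLPs.

Each nonabelian finite simple group has a *standard copy*, with explicit *standard generators*. For alternating groups this is the natural permutation group. For classical groups it is the natural absolutely irreducible quasisimple matrix group modulo scalars. For exceptional groups it is described in §4. The sporadic groups, and finitely many other small groups, are given by tables.

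Let $H=\langle Y\rangle$ be perfect with $H/\operatorname{Rad}H\cong S$ simple. To *recognise* $H$ is to construct an epimorphism $\pi$ onto the standard copy of $S$, with randomised polynomial-time procedures that evaluate $\pi$ and find preimages as SLPs in $Y$.

We use the following known results.

**(K1)** Nearly uniform random elements, with SLPs, and normal closures can be computed in Monte Carlo polynomial time [Ba91, Ser]. Here nearly uniform means that every probability is within a factor 2 of uniform. Composition series of modules over finite fields, and isomorphisms of irreducible modules, can be computed in Las Vegas polynomial time [Ró]. For permutation groups, order, constructive membership, composition factors and a presentation on the given generators can be computed in polynomial time [Ser].

**(K2)** Solvability of a matrix group can be tested in polynomial time. For a solvable matrix group, order, constructive membership and a presentation can be computed in Las Vegas polynomial time with the oracles [Lu, BBS, HLO].

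**(K3)** Write $\operatorname{Soc}(G/\operatorname{Rad}G)=T_1\times\dots\times T_r$ with each $T_i$ simple. In Monte Carlo polynomial time one can name the $T_i$, construct by SLPs perfect subgroups of $G$ mapping onto them, and test elements of $G$ for membership in $\operatorname{Rad}G$ [BB, BBS].

**(K4)** Black-box alternating groups can be recognised in polynomial time [BLNPS]. Black-box classical groups over $\mathbb F_q$ can be recognised in time polynomial in the input length and $q$ [KS]. Quasisimple classical matrix groups in defining characteristic can be recognised in polynomial time with the oracles [BK, CLO, DLO]; see also [HLO].

**(K5)** If $S$ is not a Ree group ${}^2G_2(q)$, then defining relators on suitable standard generators can be written down in time polynomial in $\log|S|$, given a primitive element of the relevant field [BGKLP, HS, GKKL1]. In alternating and classical standard copies, elements can be written in the standard generators in polynomial time.

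**(K6)** There is an absolute constant $c$ with the following property. If a simple group of Lie type over $\mathbb F_q$ is a section of $\mathrm{GL}_n(\ell)$ for a prime $\ell\nmid q$, then $q\le n^c$ [FT, LaS]; see [BB].

## 3. Twisted polynomial systems

In this section, "bounded" and $O(\cdot)$ refer to constants depending only on $n$ and $D$. We may assume that $q$ is large, since otherwise we search exhaustively.

We use classical effective elimination [Sei, Ch, HW] in the following form. Suppose a closed set is given by equations of bounded degree in boundedly many variables over a finite field $k'$. It has boundedly many geometrically irreducible components, each defined by equations of bounded degree over an extension of bounded degree. One can compute these components, their dimensions and the closures of their projections, and test inclusions, in Las Vegas time polynomial in $\log|k'|$.

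Put $\nu=1$ in the ordinary case and $\nu=2$ in the twisted case. Define an endomorphism of $\mathbb A^\nu$ over $\bar k$ by
$$\Phi(x)=x^q\quad(\nu=1),\qquad \Phi(x,y)=(y^{p^m},x^{p^{m+1}})\quad(\nu=2).$$
Then $\Phi^\nu$ is the $q$-Frobenius. The map $\Phi$ has $q$ fixed points, namely the points $a$, respectively $(a,\sigma a)$, with $a\in k$.

Let $\Phi$ act on each factor of $(\mathbb A^\nu)^n$, and write $V^\Phi$ for the set of fixed points lying in a closed set $V$. Our task is to find a point of $V^\Phi$. Call a closed set $W$ *stable* if it is irreducible over $\bar k$ and $\Phi(W)=W$.

The next lemma is a case of the twisted Lang–Weil estimate of [Hr]. We give a direct proof.

**Lemma 3.1.** *Let $W$ be stable, of dimension $e$, and defined by equations of bounded degree. Then $\nu$ divides $e$, and*
$$|W^\Phi|=q^{e/\nu}\bigl(1+O(q^{-1/4})\bigr).$$

*Proof.* Since $\Phi^\nu$ is the Frobenius, $W$ is defined over $k$ and $(\deg\Phi|_W)^\nu=q^e$. In the twisted case $q$ is not a square, so $e$ is even.

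For a prime $\ell\ne p$ we claim that
$$|W^\Phi|=\sum_i(-1)^i\operatorname{tr}\bigl(\Phi^*,H^i_c(W,\mathbb Q_\ell)\bigr).\tag{1}$$
For $\nu=1$ this is Grothendieck's trace formula.

For $\nu=2$ we use the Lefschetz–Verdier formula together with [Va, Theorem 2.1.3]. These give the following. Let $f$ be an endomorphism of a proper variety with finitely many fixed points, and with zero differential at each. Let $u:f^*\mathcal L\to\mathcal L$ be a morphism of constructible $\ell$-adic sheaves. Then the alternating trace of $u$ on cohomology is the sum of its traces on the stalks at the fixed points.

Now $\Phi$ extends to a bijective endomorphism of $(\mathbb P^1)^{2n}$ with finitely many fixed points. Its differential vanishes because $m\ge1$. Take for $\mathcal L$ the constant sheaf on $W$, extended by zero. Since $\Phi^{-1}(W)=W$, there is a canonical isomorphism $\Phi^*\mathcal L\cong\mathcal L$. Its stalk trace is 1 at fixed points in $W$ and 0 at the others. This proves (1).

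The space $H_c^{2e}$ is one-dimensional, and $\Phi^\nu$ acts on it by $q^e$. So its term in (1) has absolute value $q^{e/\nu}$. By Deligne's theorem [De] applied to $\Phi^\nu$, all other eigenvalues of $\Phi^*$ have absolute value at most $q^{(2e-1)/(2\nu)}$. The sum of the Betti numbers is bounded [Ka]. The triangle inequality gives the estimate. ∎

**Lemma 3.2.** *Let $V$ be given by equations of bounded degree over an extension of $k$ of bounded degree. In Las Vegas polynomial time one can compute a bounded list of stable sets $W_i\subseteq V$, given in the same way, such that $V^\Phi=\bigcup_i W_i^\Phi$.*

*Proof.* Let $W$ be an irreducible component of $V$. We first find equations of bounded degree for $\Phi^{-1}(W)$. In the twisted case,
$$f(\Phi(x,y))=\tilde f(y,x^p)^{p^m},$$
where $\tilde f$ is obtained from $f$ by taking $p^m$-th roots of the coefficients. So degrees grow by a factor of at most $p\le3$. In the ordinary case $f\circ\Phi$ is the $q$-th power of a polynomial of the same degree as $f$.

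Since $\Phi$ is a homeomorphism, $\Phi^{-1}(W)$ is irreducible of the same dimension as $W$. If it contains $W$, then $W$ is stable and we put it on the list. Otherwise $W\cap\Phi^{-1}(W)$ has smaller dimension and contains $W^\Phi$, and we recurse on it. The recursion has depth at most $\nu n+1$, so all parameters remain bounded. ∎

*Proof of Theorem D.* Apply Lemma 3.2 to the closed set defined by the $f_j$, with $y=x$ in the ordinary case. If the list is empty, there is no solution. Otherwise take a member $W$, of dimension $e$. If $e=0$, then $W$ is a solution.

If $e>0$, choose one of the $n$ projections $W\to\mathbb A^\nu$ that is not constant. For a fixed point $a$ of $\mathbb A^\nu$, the fibre $W_a$ is a proper closed subset of $W$. The stable sets that Lemma 3.2 produces from $W_a$ have dimension less than $e$ and divisible by $\nu$, hence at most $e-\nu$. By Lemma 3.1,
$$|W_a^\Phi|=O(q^{e/\nu-1}),\qquad \sum_a|W_a^\Phi|=|W^\Phi|\ge\tfrac12q^{e/\nu}.$$
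So $W_a^\Phi\neq\emptyset$ for a proportion of the $q$ points $a$ that is bounded away from zero.

Choose $a$ at random until the list for $W_a$ is nonempty, and replace $W$ by a member of that list. After at most $n$ such stages we reach a point. ∎

Call a subset of $k^n$ *definable* if it is given as a projection of the solution set of a system as in Theorem D, with bounded degree and boundedly many variables. Theorem D finds points in definable sets. Auxiliary variables let us use $\sigma^{-1}$ and inverse matrices. In the ordinary case we may also use variables in an extension $K/k$ of bounded degree, and the map $t\mapsto t^q$ on $K$, by expanding in a $k$-basis.

### The Lang–Steinberg theorem

Fix a simple Chevalley group scheme $\mathbf G\le\mathrm{SL}_n$ over $\mathbb Z$. In characteristic $p$, consider a Steinberg endomorphism in standard form
$$F(g)=\gamma(g^{(p^j)}).$$
Here $g^{(p^j)}$ is the entrywise power, and $\gamma$ is a graph automorphism (possibly trivial) or an exceptional isogeny. Let $\delta\le3$ be the order of $\gamma$ in the first case, and let $\delta=2$ in the second. Then $F^\delta$ is the entrywise Frobenius of a finite field $K$.

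**Corollary 3.3.** *Given $p$, $F$, a finite field $L\supseteq K$ and $c\in\mathbf G(L)$, one can decide whether $F(a)^{-1}a=c$ has a solution $a\in\mathbf G(L)$, and find one, in Las Vegas time polynomial in $\log|L|$, without oracles.*

*Proof.* Put $c'=F^{\delta-1}(c)\cdots F(c)c$. Every solution lies in
$$\{a\in M_n(L):a=a^{(|K|)}c'\}.$$
This is the fixed space of a semilinear map, so it has dimension at most $n^2$ over $K$. As in [CM, §3], linear algebra gives a $K$-basis $(a_i)$.

Write $a=\sum t_ia_i$. The conditions $a\in\mathbf G$ and $a=F(a)c$ have bounded degree in the $t_i$ and $t_i^{p^j}$, because $\gamma$ is given by fixed polynomials. For a graph automorphism, $t\mapsto t^{p^j}$ is linear over $k=\mathbb F_{p^j}$. For an exceptional isogeny it is $\sigma^{-1}$ on $k=K$. Expand the equations in a $k$-basis of $L$ and apply Theorem D. ∎

## 4. Exceptional groups

Let $S$ be an exceptional simple group over $k=\mathbb F_q$. Groups of bounded order are handled by enumeration, so assume that $q$ exceeds a suitable absolute constant.

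Write $S=\hat S/Z(\hat S)$, where $\hat S=\mathbf G^F$ and $\mathbf G$ is simply connected. Then $\hat S$ is the universal cover of $S$. Let $K=\mathbb F_{q^2}$ for ${}^2E_6$, let $K=\mathbb F_{q^3}$ for ${}^3D_4$, and let $K=k$ otherwise. Take $\sigma$ twisted exactly for the Suzuki and Ree groups.

Let $\mathfrak g_K$ be the $K$-span of a Chevalley basis of $\mathfrak g=\operatorname{Lie}\mathbf G$. The standard copy of $S$ is the image of $\hat S$ in $\mathrm{GL}(\mathfrak g_K)$. Its degree is at most 248.

**Lemma 4.1.** *The standard copy is definable.*

*Proof.* Let $U$ and $U^-$ be the standard opposite Sylow $p$-subgroups. The elements of $U$ are the products $\prod_{\alpha>0}x_\alpha(t_\alpha)$, with $t_\alpha\in K$, that satisfy
$$\prod_{\alpha>0}x_\alpha(t_\alpha)=\prod_{\alpha>0}F(x_\alpha(t_\alpha)).$$
This equation can be tested in the adjoint representation, which is injective on unipotent subgroups.

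The matrix $x_\alpha(t)$ is a fixed integral polynomial in $t$. Also $F(x_\alpha(t))=x_{\alpha'}(\pm t')$ for a known root $\alpha'$, where $t'$ is $t^q$ or $\sigma^{\pm1}(t)$. So $U$ is definable, and likewise $U^-$. Finally, $S$ is a product of boundedly many copies of $U$ and $U^-$ [LP]; in fact $S=(UU^-)^2$ [GLMS]. ∎

### Writing elements as words

The group $S$ has a cyclic maximal torus $A$ with $C_S(A)=A$ and $|N_S(A):A|\le30$, of the following order. These are the Coxeter tori and their twisted analogues; see [We, GM].

| $S$ | order of $A$ |
|---|---|
| ${}^2B_2(q)$, ${}^2G_2(q)$ | $q+\sqrt{pq}+1$ |
| ${}^2F_4(q)$ | $q^2+\sqrt{2q^3}+q+\sqrt{2q}+1$ |
| $G_2(q)$ | $q^2-q+1$ |
| ${}^3D_4(q)$, $F_4(q)$ | $q^4-q^2+1$ |
| $E_6(q)$, ${}^2E_6(q)$ | $(q^6\pm q^3+1)/(3,q\mp1)$ |
| $E_7(q)$ | $(q+1)(q^6-q^3+1)/(2,q-1)$ |
| $E_8(q)$ | $q^8+q^7-q^5-q^4-q^3+q+1$ |

**Lemma 4.2.** *Let $n=2000$. For independent nearly uniform $g_1,\dots,g_n\in S$, we have $S=A^{g_1}\cdots A^{g_n}$ with probability $1-O(1/q)$.*

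*Proof.* At the cost of a factor $2^n$ in the failure probability, we may take the $g_i$ uniform. Let $\mu$ be the convolution of the uniform distributions on $A^{g_1},\dots,A^{g_n}$.

Consider a unitary irreducible representation with character $\chi\ne1$. In it, $\mu$ acts as $P_1\cdots P_n$, where $P_i$ is the orthogonal projection onto the fixed space of $A^{g_i}$. By Schur's lemma,
$$\mathbb E P_i=\theta_\chi I,\qquad \theta_\chi=\frac1{|A|}\sum_{a\in A}\frac{\chi(a)}{\chi(1)}.$$
Gluck's bound [Gl] implies $|\chi(a)|/\chi(1)=O(q^{-1/4})$ for $a\ne1$. Since $|A|\ge q$, we get $\theta:=\max_{\chi\ne1}\theta_\chi=O(q^{-1/4})$.

Using $P_i^2=P_i$ and averaging over $g_n,\dots,g_1$ in turn gives
$$\mathbb E\operatorname{tr}(P_1\cdots P_nP_n\cdots P_1)=\theta_\chi^n\,\chi(1).$$
By Plancherel's formula,
$$\mathbb E\Bigl[|S|\sum_{s\in S}\bigl(\mu(s)-|S|^{-1}\bigr)^2\Bigr]=\sum_{\chi\ne1}\chi(1)^2\theta_\chi^n\le|S|\theta^n.$$
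If $\mu$ vanishes somewhere, the bracketed quantity is at least $1/|S|$. By Markov's inequality this has probability at most $|S|^2\theta^n$. Since $|S|\le q^{248}$, this is $O(q^{496-500})$. ∎

**Proposition 4.3.** *Given any generating set of the standard copy $S$, and $s\in S$, one can write $s$ as an SLP in that set in Las Vegas polynomial time with the oracles.*

*Proof.* Choose random $g,g_1,\dots,g_n\in S$, with SLPs. The proportion of elements that generate a conjugate of $A$ is
$$\varphi(|A|)/|N_S(A)|\gg1/\log\log q.$$
Suppose that $g$ is such an element and that the conclusion of Lemma 4.2 holds for $\langle g\rangle$. Then the system
$$a_i\in S,\qquad a_ig=ga_i\quad(1\le i\le n),\qquad a_1^{g_1}\cdots a_n^{g_n}=s$$
has a solution. By Lemma 4.1 and Theorem D we can find one.

Since $C_S(g)=\langle g\rangle$, each $a_i$ is a power $g^{e_i}$. The matrix $g$ has order prime to $p$, so it can be diagonalised over an extension of bounded degree. The oracles give $e_i$ modulo the order of each eigenvalue, and hence modulo the order of $g$. Repeated squaring now gives an SLP for $s=\prod_i(g^{e_i})^{g_i}$.

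Check the SLP by evaluating it, and start again if any step fails. ∎

### Reaching the standard copy

Let $H\le\mathrm{GL}(V)$, with $V=\mathbb F_p^d$, be as in Theorem C. It is a quotient of $\hat S$. The next lemma locates a module of bounded dimension.

**Lemma 4.4.** *The $K\hat S$-modules $\operatorname{End}(V)\otimes K$ and $\mathfrak g_K$ have a common nontrivial composition factor.*

*Proof.* Non-isomorphic irreducible modules have no common constituent after extension of scalars. So it suffices to work over $\bar k$.

As $\hat S$ is perfect, $V\otimes\bar k$ has a nontrivial composition factor. By Steinberg [St], this is the restriction of an irreducible $\mathbf G$-module $L(\lambda)$. Write $\lambda=p^j\mu$ with $\mu$ not divisible by $p$. The restriction of $L(\mu)$ is a Galois conjugate of the restriction of $L(\lambda)$. It is therefore irreducible, and it occurs in $V\otimes\bar k$ because $V$ is defined over $\mathbb F_p$.

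Choose a simple root $\alpha$ with $p\nmid\langle\mu,\alpha^\vee\rangle$. Then $[e_\alpha,e_{-\alpha}]$ acts on a highest weight vector by a nonzero scalar. So $e_\alpha$ acts on $L(\mu)$ as a nonzero nilpotent operator.

Thus the image of the equivariant map $\mathfrak g\to\operatorname{End}L(\mu)$ contains a nonscalar operator. By Schur's lemma, $\hat S$ acts nontrivially on this image. Being perfect, it acts nontrivially on some composition factor of the image. That factor occurs in both modules. ∎

*Proof of Theorem C.* Compute the composition factors of $\operatorname{End}(V)\otimes K$ under $H$, and those of $\mathfrak g_K$ under $S$. Choose random $h_1,h_2\in H$. With probability bounded away from zero they generate $H/Z(H)$ [LSh], and hence generate $H$.

Consider each pair of nontrivial factors of equal dimension, with matrix representations $\rho$ of $H$ and $\rho'$ of $S$. The dimension is at most 248. The representation $\rho'$ is faithful, and the entries of $\rho'(s)$ are linear in those of $s$. Apply Theorem D to the following system in matrices $a,b,s_1,s_2$:
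$$ab=1,\qquad s_i\in S,\qquad a\rho(h_i)b=\rho'(s_i)\quad(i=1,2).$$
By Lemma 4.4, it has a solution for some pair.

Given a solution, use Theorem D to check that $a\rho(y)a^{-1}\in\rho'(S)$ for every $y\in Y$. The check succeeds if $h_1,h_2$ generate $H$.

When it succeeds, $a\rho(H)a^{-1}$ is a nontrivial quotient of $H$ contained in $\rho'(S)$. Every nontrivial quotient of $H$ has order at least $|S|$, so the two groups are equal. Hence
$$\pi(h)=\rho'^{-1}\bigl(a\rho(h)a^{-1}\bigr)$$
is an epimorphism $H\to S$. Theorem D evaluates it. Proposition 4.3, applied to $\pi(Y)$, supplies preimages as SLPs. ∎

### Simple quotients of perfect matrix groups

Enlarge the constant $c$ of (K6) so that $2^c$ exceeds the absolute lower bounds imposed on $q$. Call a simple group *large*, relative to $d$, if it is of Lie type over $\mathbb F_q$ with $q>(2d)^c$.

**Lemma 4.5.** *Let $H\le\mathrm{GL}_d(p)$ be perfect, with $H/\operatorname{Rad}H\cong S$ simple and large. Then $S$ has characteristic $p$. On each composition factor of $\mathbb F_p^d$, the group induced by $H$ is trivial or is quasisimple with central quotient $S$.*

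*Proof.* The first assertion is (K6). Since $H$ is perfect, every proper normal subgroup lies in $\operatorname{Rad}H$. So every nontrivial quotient of $H$ maps onto $S$.

Let $\bar H\ne1$ be the group induced on a composition factor. Then $O_p(\bar H)=1$. For a prime $\ell\ne p$, the group $P=O_\ell(\bar H)$ is monomial over $\bar{\mathbb F}_p$. Its diagonal subgroup needs at most $d$ generators, and the quotient has order at most $\ell^d$. So $P$ needs at most $2d$ generators.

By (K6), $\bar H$ acts trivially on the Frattini quotient of $P$. It therefore induces an $\ell$-group of automorphisms of $P$, which is trivial because $\bar H$ is perfect. Thus the Fitting subgroup of $\operatorname{Rad}\bar H$ is central in $\bar H$. The Fitting subgroup of a solvable group contains its own centraliser, so $\operatorname{Rad}\bar H$ is central. ∎

**Proposition 4.6.** *Every perfect $H\le\mathrm{GL}_d(p)$ with $H/\operatorname{Rad}H$ isomorphic to a given simple group $S$ can be recognised in Monte Carlo polynomial time with the oracles.*

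*Proof.* If $S$ is large, pass to a nontrivial composition factor of $\mathbb F_p^d$. By Lemma 4.5 we can apply Theorem C or (K4).

Otherwise treat $H/\operatorname{Rad}H$ as a black-box group, using (K3) as the identity test. If $S$ is alternating or classical, apply (K4). In the remaining cases $|S|$ is polynomial in $d$. Enumerate the group and try all images of a generating pair. ∎

## 5. Certifying Ree groups

Let $Y$ be a tuple of matrices generating $H$. Let $\bar Y$ be a tuple of the same length generating a simple group $S$. Call a list $\mathcal R$ of relators satisfied by $\bar Y$ *sufficient for $Y$* if $\bar Y\mapsto Y$ extends to a homomorphism
$$S\longrightarrow H/\langle\mathcal R(Y)^H\rangle.$$
Defining relators of $S$ are sufficient for every $Y$. For Ree groups we construct relators that are sufficient for the given $Y$.

**Proposition 5.1.** *Let $S={}^2G_2(q)$, with $q=3^{2m+1}$ sufficiently large. There is a randomised polynomial-time algorithm with the oracles that takes a tuple $Y$ in $\mathrm{GL}_d(3)$ and a generating tuple $\bar Y$ of $S$, and either fails or outputs relators sufficient for $Y$. If $Y\mapsto\bar Y$ extends to a homomorphism whose kernel is a 3-group, it fails with probability at most $1/2$.*

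*Proof.* Let $\mathcal F$ be the free group on the index set of the tuples, and let $\mathcal K=\ker(\mathcal F\to S)$. Let $P$ be the image of $\mathcal K$ in $H$, and put $V=\mathbb F_3^d$. We need $\mathcal R\subseteq\mathcal K$ such that $\mathcal R(Y)$ has normal closure $P$ in $H$.

**Step 1: certify that $P$ is a 3-group.** Let $E_0,\dots,E_{2m}$ be the Galois twists of the self-dual 7-dimensional $kS$-module, which is obtained as a composition factor of $\mathfrak g_k$. We have $\operatorname{Sym}^2E_j=k\oplus E_j'$, with $E_j'$ irreducible of dimension 27. By Steinberg's tensor product theorem for the Ree groups [St, §12], the irreducible $kS$-modules are exactly
$$\bigotimes_{j=0}^{2m}M_j,\qquad M_j\in\{k,E_j,E'_j\}.$$

Apply the following test to each composition factor $L$ of the $k\mathcal F$-module $V\otimes k$. If $L$ is trivial, accept. Otherwise search for an index $j$ and a composition factor $L'$ of $L\otimes E_j$ such that

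* $\dim L'<\dim L$, and
* $L$ is a composition factor of $L'\otimes E_j$.

If there is no such pair, fail. If there is one, repeat with $L'$ in place of $L$. By (K1) this takes polynomial time.

If $\mathcal K$ acts trivially on $L'$, then it acts trivially on $L$. So acceptance for all $L$ proves that $P$ is unipotent.

Conversely, suppose $P$ is a 3-group. Then every $L$ encountered is an irreducible $kS$-module. If $L$ is nontrivial, form $L'$ by replacing one tensor factor $E_j$ by $k$, or one factor $E'_j$ by $E_j$. Then $L$ is a direct summand of $L'\otimes E_j$, and self-duality gives $\operatorname{Hom}(L',L\otimes E_j)\ne0$. So the search succeeds at every stage.

Assume from now on that the test has accepted. Compute the set $\mathcal M$ of composition factors of the $\mathbb F_3H$-module $\operatorname{End}(V)$. The normal 3-subgroup $P$ acts trivially on them, so they are $S$-modules.

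Every chief factor of $H$ inside $P$ is isomorphic to a member of $\mathcal M$. To see this, let $J_i$ be the space of endomorphisms that move each term of a fixed composition series of $V$ down at least $i$ steps. Put $P_i=P\cap(1+J_i)$. Then $P=P_1$, and $g\mapsto g-1$ embeds $P_i/P_{i+1}$ equivariantly in $J_i/J_{i+1}$. Now apply the Jordan–Hölder theorem.

**Step 2: a checkable criterion.** Let $B$ be the standard Borel subgroup of $S$. Its index is $q^3+1$. For $g\notin B$, the group $B\cap B^g$ has order $q-1$, which is prime to 3. By the Cartan–Eilenberg stable elements theorem, restriction is therefore an isomorphism
$$H^1(S,M)\cong H^1(B,M)\qquad(M\in\mathcal M).\tag{2}$$

Compute a presentation of the solvable group $B$ by (K2). Write its generators as SLPs in $\bar Y$ by Proposition 4.3. Substituting these in its relators gives a list $\mathcal R_B\subseteq\mathcal K$.

*Claim.* Let $\mathcal R_B\subseteq\mathcal R\subseteq\mathcal K$ and $\Gamma=\mathcal F/\langle\mathcal R^{\mathcal F}\rangle$. If
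$$\dim H^1(\Gamma,M)=\dim H^1(B,M)\quad\text{for all }M\in\mathcal M,\tag{3}$$
then $\mathcal R$ is sufficient for $Y$.

Suppose not. Then there is a chief factor $P/P_0$ of $H$ with $\mathcal R(Y)\subseteq P_0$. It is isomorphic to some $M\in\mathcal M$. Let $\mathcal K_0$ be the preimage of $P_0$ in $\mathcal K$. Then $\mathcal E=\mathcal F/\mathcal K_0$ is a quotient of $\Gamma$, and there is an extension
$$1\to M\to\mathcal E\to S\to1.$$
It splits over $B$, because the relators $\mathcal R_B$ hold in $\mathcal E$. Since $3\nmid|S:B|$, Gaschütz's theorem gives $\mathcal E\cong M\rtimes S$.

The $M$-component of the surjection $\Gamma\to M\rtimes S$ is a 1-cocycle that is nonzero on $\ker(\Gamma\to S)$. Coboundaries and cocycles inflated from $S$ vanish on that kernel. Inflation is injective on $H^1$, so $\dim H^1(\Gamma,M)>\dim H^1(S,M)$. This contradicts (2) and (3), and proves the claim.

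Condition (3) can be checked by linear algebra. A cocycle of a finitely presented group is given by its values on the generators, subject to the linear conditions that it vanish on the relators. These conditions are obtained by evaluating the SLPs in the semidirect product.

**Step 3: find the relators.** For each $M\in\mathcal M$ choose a basis of $Z^1(\mathcal F,M)\cong M^{|Y|}$. Together these cocycles define a homomorphism
$$\zeta:\mathcal F\to\tilde M\rtimes S,$$
where $\tilde M$ has one summand $M$ for each basis cocycle. The dimension of $\tilde M$ is polynomial, and $\zeta(\mathcal K)=\zeta(\mathcal F)\cap\tilde M$ is a subspace.

Choose an SLP $u$ with $\zeta(u)$ nearly uniform in $\zeta(\mathcal F)$. Apply Proposition 4.3 to the element $u(\bar Y)$, with fresh random bits, to get an SLP $v$ with $v(\bar Y)=u(\bar Y)$. Then $uv^{-1}\in\mathcal K$. Conditional on $u(\bar Y)$ and $v$, the distribution of $\zeta(uv^{-1})$ is within a factor 4 of uniform on $\zeta(\mathcal K)$. So it avoids any given proper subspace with probability at least $1/6$.

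Let $\mathcal R$ consist of $\mathcal R_B$ and $O(\dim\tilde M)$ such relators. With high probability, $\zeta(\mathcal R)$ spans $\zeta(\mathcal K)$. In that case every cocycle $\mathcal F\to M$ that vanishes on $\mathcal R$ vanishes on $\mathcal K$. Hence $H^1(\Gamma,M)=H^1(S,M)$, and (3) holds.

Output $\mathcal R$ if (3) holds, and fail otherwise. By the claim, any output is correct. ∎

## 6. Proof of Theorem A

We can write elements of any relevant standard copy as SLPs in its standard generators. For this we use (K5) for alternating and classical groups, Proposition 4.3 for large exceptional groups, and enumeration otherwise. Every such SLP is checked by evaluation.

**Lemma 6.1.** *Let $\Sigma=S_1\times\dots\times S_r$ be a product of such standard copies. Let automorphisms $\alpha_x$ $(x\in X)$ and their inverses be given by their values on the standard generators. In Las Vegas polynomial time with the oracles one can:*

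1. *construct a permutation representation of $\mathcal A=\langle\alpha_x:x\in X\rangle$ with kernel $\mathcal A\cap\operatorname{Inn}\Sigma$, and evaluate it on any given member of $\mathcal A$;*
2. *find the element of $\Sigma$ that induces a given inner automorphism.*

*Proof.* Rewriting in standard generators lets us evaluate and compose automorphisms. We can also decide whether an automorphism $\alpha$ of $S_i$ is inner, and find the element inducing it, as follows.

* For groups of bounded order, enumerate.
* For $A_n$ with $n>6$, the images of the 3-cycles determine the inducing permutation. Test its parity.
* For exceptional groups, apply Theorem D to the system $s\in S_i$, $us=s\alpha(u)$, where $u$ runs over the standard generators.
* For classical groups, take unipotent generators $u$ of the natural quasisimple group. The image of each under $\alpha$ has a unique unipotent lift $u'$. By Schur's lemma, the linear system $us=su'$ has a solution space of dimension at most one. Find the solutions of determinant 1 by root finding. Test them for membership using the form and, where relevant, the spinor norm or Dickson invariant.

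This proves (2).

Let $D_i\le\mathcal A$ consist of the automorphisms that normalise $S_i$ and are inner on it. Its index is at most $r|\operatorname{Out}S_i|=O(r\log|S_i|)$. We can test membership in $D_i$, so we can enumerate its cosets and compute the action on them. The action on the union of these coset spaces has kernel $\mathcal A\cap\operatorname{Inn}\Sigma$. ∎

### The algorithm

Assume $X=X^{-1}$, and write $O=\operatorname{Rad}G$. We use Monte Carlo subroutines to construct some data, and then verify the data. The algorithm reports failure if a subroutine fails or exceeds its polynomial time bound.

**1. Recognise the socle factors.** By (K3), find perfect subgroups $H_i$ mapping onto the simple factors $T_i$ of $\operatorname{Soc}(G/O)$. We can compute the action of $G$ on these factors, since $T_i^g=T_j$ exactly when $[H_i^g,H_j]\not\le O$. Schreier generators then give the stabiliser of $T_i$.

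Replace $H_i$ by its normal closure in this stabiliser. It is now perfect, and normal with solvable quotient in the preimage of $T_i$. So it is the last term of the derived series of that preimage, and $G$ permutes the $H_i$.

By Proposition 4.6, construct epimorphisms $\pi_i:H_i\to S_i$ onto standard copies.

**2. Find sufficient relators.** Choose a generating tuple $Y_i$ of $H_i$, given by SLPs in $X$, such that $\bar Y_i=\pi_i(Y_i)$ contains the standard generators. Write the other members of $\bar Y_i$ in the standard generators. Then construct relators $\mathcal R_i$ on $\bar Y_i$ as follows.

* If $S_i$ is not a Ree group ${}^2G_2(q)$, use (K5) and the expressions just found to get defining relators.
* If $S_i={}^2G_2(q)$ is not large, get defining relators from its Cayley graph.
* If $S_i={}^2G_2(q)$ is large, use Proposition 5.1.

In the last case the hypothesis for success holds. By Lemma 4.5 we have $p=3$. The Schur multiplier of $S_i$ is trivial, so the same lemma shows that $\ker\pi_i=\operatorname{Rad}H_i$ acts trivially on every composition factor of $\mathbb F_3^d$. Hence $\ker\pi_i$ is a 3-group.

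In all three cases, any list $\mathcal R_i$ that is output is sufficient for $Y_i$, even if Step 1 has erred.

**3. Record the conjugation action.** Put $\Sigma=\prod_i S_i$. Let $Y$ and $\bar Y$ be the concatenations of the $Y_i$ and of the $\bar Y_i$.

For $x\in X$ and $y\in Y$, the element $y^x$ lies in a known $H_j$. Find an SLP $w_{x,y}$ with $w_{x,y}(\bar Y)=\pi_j(y^x)$. Let $\alpha_x$ be the assignment $\bar y\mapsto w_{x,y}(\bar Y)$.

**4. Compute the outer action.** Apply Lemma 6.1 to the $\alpha_x$. This gives their image $Q\le\operatorname{Out}\Sigma$ as a permutation group. Compute $|Q|$ and a presentation of $Q$ on $X$.

For each relator $u$ of this presentation, the automorphism $u(\alpha)$ is inner. Find an SLP $v_u$ such that $v_u(\bar Y)$ induces it.

**5. Verify.** Let $N$ be the normal closure in $G$ of the following elements:

* (a) the members of $\mathcal R_i(Y_i)$, for all $i$;
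* (b) the commutators $[y,y']$, for $y\in Y_i$, $y'\in Y_j$ and $i\ne j$;
* (c) the elements $y^x\,w_{x,y}(Y)^{-1}$;
* (d) the elements $u(X)\,v_u(Y)^{-1}$.

Compute $N$ exactly by (K2). That is, add conjugates under $X$ until the subgroup is closed, and fail if it ever becomes nonsolvable. Each addition at least doubles the order, so this takes polynomial time. Fail also if some $Y_i$ is contained in $N$. Otherwise output
$$\operatorname{Rad}G=N,\qquad |G|=|N|\,|\Sigma|\,|Q|.\tag{4}$$

### The algorithm succeeds with high probability

Suppose no subroutine errs or fails. Then the elements (a), (b) and (c) lie in $O$. The elements (d) centralise the socle of $G/O$. That socle has trivial centraliser, so they too lie in $O$. Thus $N\le O$ is solvable and contains no $Y_i$, and the verification succeeds.

### Every output is correct

Now assume only that the verification succeeded.

By (a) and sufficiency, $\bar Y_i\mapsto Y_i$ defines a homomorphism $S_i\to G/N$. It is nontrivial because $Y_i\not\subseteq N$, so it is injective. By (b), these maps combine to a homomorphism $\Sigma\to G/N$. Its kernel is a product of some of the $S_i$, and is therefore trivial. Write its image as $L/N$.

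By (c), $L$ is normal in $G$, and $x$ induces $\alpha_x$ on $L/N\cong\Sigma$. In particular, the $\alpha_x$ really are automorphisms, with inverses $\alpha_{x^{-1}}$. So the Las Vegas computation in Step 4 had valid input, and its output is correct.

Conjugation therefore gives an epimorphism $G/L\to Q$. By (d), the defining relators of $Q$ hold in $G/L$, so this is an isomorphism. This proves the order formula in (4).

It also shows that $L/N$ has trivial centraliser in $G/N$. A solvable normal subgroup of $G/N$ meets $L/N$ trivially, so it centralises $L/N$ and is trivial. Hence $N=\operatorname{Rad}G$.

The composition factors of $G$ are the $S_i$, those of the permutation group $Q$, and the cyclic groups given by the prime factorisation of $|N|$.

### Membership

Given a matrix $g$, compute $|G|$ and $|\langle G,g\rangle|$. Then $g\in G$ exactly when they agree.

If they agree, compute the automorphism of $\Sigma$ induced by $g$, as in Step 3. Constructive membership in $Q$ gives an SLP $u$ such that $g\,u(X)^{-1}$ induces an inner automorphism. Lemma 6.1 gives an SLP $v$ with
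$$g\,u(X)^{-1}v(Y)^{-1}\in N.$$
Write this element in the generators of $N$ by (K2). All generators involved are known as SLPs in $X$, so we obtain an SLP for $g$, which we check by evaluation. This proves Theorem A. ∎

*Proof of Corollary B.* An oracle answer can be checked in deterministic polynomial time, by multiplication and primality testing or by exponentiation. The random bits and oracle answers of a successful run are therefore a polynomial-size certificate for its output. Such a run exists for every input, and no run with correct oracle answers gives a wrong output. This proves the first assertion.

For the second, answer the oracle queries by Shor's algorithms [Sh] and check each answer. ∎
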